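\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Tt}{\mathbb{T}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ww}{\mathcal{W}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Periodic optimization over cat maps]
{Periodic optimization of real-analytic functions over cat maps}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $T$ be the automorphism of the two-dimensional torus given by a hyperbolic matrix in $SL_2(\Zz)$. We prove that an open and dense set of real-analytic functions have a unique maximizing measure, and that this measure is supported on a periodic orbit. This settles the Yuan--Hunt conjecture for these maps in the analytic category. The same holds in every topological vector space which embeds continuously in the Lipschitz functions and contains the trigonometric polynomials as a dense subspace. In fact, a stable periodic maximizing measure can be created by changing finitely many Fourier coefficients, each by less than an arbitrarily prescribed amount.
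\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\noindent
Let $\Tt^2=\Rr^2/\Zz^2$ and let $A\in SL_2(\Zz)$ be a matrix with $|\tr A|>2$. The map $T\colon\Tt^2\to\Tt^2$, $T(x)=Ax$, is called a \textit{cat map}. Given a continuous function $f\colon\Tt^2\to\Rr$, set
$$
\beta(f)=\max_\mu\int f\,d\mu,
$$
where $\mu$ runs over the $T$-invariant Borel probability measures. A measure which attains the maximum is a \textit{maximizing measure} of $f$. An invariant probability measure carried by a periodic orbit is a \textit{periodic measure}. We say that a Lipschitz function $f$ is \textit{locked} if one and the same periodic measure is the unique maximizing measure of $f+h$, for every $h$ whose Lipschitz constant $\Lip(h)$ is small enough.

Following numerical work of Hunt and Ott \cite{HO96}, Yuan and Hunt \cite[Conjecture 1.1]{YH99} conjectured that, over an Axiom A or uniformly expanding system, a generic smooth function has a periodic maximizing measure. The problem for general spaces of regular functions is known as the typical periodic optimization conjecture, see \cite[Conjecture 7.3]{Je19}. Contreras \cite{Co16} proved it for Lipschitz functions over expanding maps. Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ19} proved it for H\"older, Lipschitz and $C^1$ functions over a class of systems which includes the Anosov diffeomorphisms. For the measure-theoretic form of the problem, see \cite{Bo00,BZ16,HKL26}.

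The perturbations in \cite{Co16,HLMXZ19} are built from the distance to a long periodic orbit, and they have no counterpart among analytic functions. The closest result to ours is that of Gao, Shen and Zhang \cite{GSZ25}, who proved the conjecture for real-analytic functions over real-analytic expanding maps of the circle. Their proof uses that the phase space is one-dimensional. To our knowledge, the analytic case was not known for any Anosov diffeomorphism. Our goal is to prove it for all cat maps.

Let $\varphi_1,\varphi_2,\ldots$ be a list of the functions $\cos(2\pi k\cdot x)$ and $\sin(2\pi k\cdot x)$, where $k$ runs over $\Zz^2\setminus\{0\}$ up to sign. Together with the constants they span the space $\Pp$ of real trigonometric polynomials.

\begin{theorem}\label{th:main}
Let $T$ be a cat map, let $f\in\Pp$ and let $(\varepsilon_j)_{j\geq1}$ be any sequence of positive numbers. Then there is a finite sum $g=\sum_j t_j\varphi_j$, with $|t_j|<\varepsilon_j$ for all $j$, such that $f+g$ is locked.
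\end{theorem}

We stress that $\varepsilon_j$ may tend to zero arbitrarily fast. For this reason the theorem applies to spaces of functions of arbitrarily high regularity.

\begin{corollary}\label{cor:main}
Let $T$ be a cat map and let $\mathcal B$ be a topological vector space of real functions on $\Tt^2$. Assume that $\mathcal B$ embeds continuously in the space of Lipschitz functions and contains $\Pp$ as a dense subspace. Then the locked functions form an open and dense subset of $\mathcal B$. In particular, this holds for
\begin{enumerate}
\item[(i)] the space $C^\omega(\Tt^2)$ of real-analytic functions, with its inductive limit topology;
\item[(ii)] the Banach space of real functions with a holomorphic extension to $\{|\operatorname{Im}z_1|,|\operatorname{Im}z_2|<\rho\}$ which is continuous up to the boundary, for every $\rho>0$;
\item[(iii)] the Fr\'echet space of real functions with an entire extension;
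\item[(iv)] the spaces $C^r(\Tt^2)$, $r=1,2,\ldots,\infty$.
\end{enumerate}
\end{corollary}

The proof rests on a differential operator which commutes with $T$. Let $e_s$ and $e_u$ be contracting and expanding eigenvectors of $A$, let $\partial_s$ and $\partial_u$ be the derivatives along them, and set
$$
L=\partial_s\partial_u .
$$
For instance, for $T(x_1,x_2)=(2x_1+x_2,x_1+x_2)$ one may take $L=\partial_2^2+\partial_1\partial_2-\partial_1^2$.

\begin{defn}\label{def:twist}
A function $f\in C^3(\Tt^2)$ is \textit{twisting} if $\int Lf\,d\mu\neq0$ for every maximizing measure $\mu$ of $f$.
\end{defn}

Theorem~\ref{th:main} will be deduced from the next two results. The first says that very few twisting functions lack a periodic maximizing measure.

\begin{theorem}\label{th:dim}
There are Borel sets $E_1,E_2,\ldots\subset C^0(\Tt^2)$ such that:
\begin{enumerate}
\item[(a)] every twisting function without a periodic maximizing measure belongs to some $E_j$;
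\item[(b)] for every $j\geq1$ and every $f\in C^0(\Tt^2)$, the set $\{t\in\Rr\colon f+t\varphi_j\in E_j\}$ has Hausdorff dimension zero.
\end{enumerate}
\end{theorem}

The second says that twisting functions are dense.

\begin{theorem}\label{th:twist}
Let $f\in\Pp$ and let $(\varepsilon_j)_{j\geq1}$ be positive numbers. Then there is a finite sum $g=\sum_j t_j\varphi_j$, with $|t_j|<\varepsilon_j$ for all $j$, such that $f+g$ is twisting.
\end{theorem}

The difficulty in Theorem~\ref{th:twist} is that the maximizing measure moves with the function, and it might move so as to keep $\int Lf\,d\mu$ equal to zero. We show that $\beta$ would then be constant along the solutions of $\dot f=Lf$. This equation is ill-posed in both directions of time, and as a result the Fourier coefficients of a maximizing measure would decay at a rate which is possible only for Lebesgue measure.

Our arguments use that $T$ is linear, that the dimension is two and that $\det A=1$. We do not treat other Anosov diffeomorphisms, and we do not prove that twisting functions are typical in the sense of measure.

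Section~\ref{sec:preliminary} collects three lemmas on invariant measures. In Section~\ref{sec:ordered} we study invariant sets which are locally monotone in the stable and unstable coordinates, and the periodic orbits close to them. In Section~\ref{sec:twist} we show that the maximizing measures of a twisting function live on such a set, and we prove Theorem~\ref{th:twist}. Theorems~\ref{th:dim} and~\ref{th:main} and Corollary~\ref{cor:main} are proved in Section~\ref{sec:proof}.

\section{Preliminary results}\label{sec:preliminary}

\noindent
Write $Ae_u=\lambda e_u$ and $Ae_s=\lambda^{-1}e_s$, and let $\Lambda=|\lambda|>1$. For $v=v_se_s+v_ue_u\in\Rr^2$ we use the norm $|v|=\max\{|v_s|,|v_u|\}$, and we denote by $d$ the induced distance on $\Tt^2$. Both $T$ and $T^{-1}$ are $\Lambda$-Lipschitz. A \textit{box} is the projection to $\Tt^2$ of a parallelogram with sides parallel to $e_s$ and $e_u$. The letters $C$ and $c$ denote positive constants whose values may change from line to line.

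Fix $0<r_0<1/2$ such that every nonzero vector of $\Zz^2$ has norm greater than $10\Lambda r_0$. When $d(x,y)\leq r_0$, we write $y-x$ for the unique vector $v$ with $|v|\leq r_0$ and $y=x+v$. Let $m,n\geq0$. If $d(T^jx,T^jy)\leq r_0$ for $-m\leq j\leq n$, then $T^jy-T^jx=A^j(y-x)$ for these $j$, and therefore
\begin{equation}\label{eq:exp}
|(y-x)_s|\leq r_0\Lambda^{-m},\qquad |(y-x)_u|\leq r_0\Lambda^{-n}.
\end{equation}
We also recall the Anosov closing lemma. If $(y_t)_{t\in\Zz}$ is a $p$-periodic sequence with $d(Ty_t,y_{t+1})\leq\eta$ for all $t$, then there is a point $z$ with $T^pz=z$ and $d(T^tz,y_t)\leq C\eta$ for all $t$, where $C$ depends only on $A$.

The following lemma is the case of cat maps of a theorem of Lopes and Thieullen \cite{LT03} on transitive Anosov diffeomorphisms.

\begin{lemma}\label{lem:subaction}
For every Lipschitz function $f$ there is a H\"older function $U$ such that
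\begin{equation}\label{eq:R}
R:=\beta(f)+U\circ T-U-f\geq0 .
\end{equation}
\end{lemma}

For each Lipschitz $f$ we fix such a function $U$ and set
$$
K_f=\{x\in\Tt^2\colon R(T^nx)=0\text{ for all }n\in\Zz\}.
$$
Integrating \eqref{eq:R}, we see that an invariant probability measure is maximizing if, and only if, it is supported in $K_f$. So $K_f$ is a nonempty compact invariant set.

The next lemma is of a well-known type, see \cite{YH99,CLT01} and \cite[Section 2]{GSZ25}. We include its short proof.

\begin{lemma}\label{lem:lock}
Let $f$ be a Lipschitz function with a periodic maximizing measure. Then there is $q\in\Pp$ such that $f-\varepsilon q$ is locked for every $\varepsilon>0$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the periodic orbit and let
$$
q(x)=\prod_{y\in\gamma}\big(2-\cos2\pi(x_1-y_1)-\cos2\pi(x_2-y_2)\big).
$$
This function is nonnegative and vanishes exactly on $\gamma$. In this proof the constants may depend on $\gamma$. Choose $0<\rho\leq r_0$ so that distinct points of $\gamma$ are more than $(1+\Lambda)\rho$ apart, and let $B=\{x\colon d(x,\gamma)>\rho\}$. If $T^jx\notin B$ for $|j|\leq m$, then this piece of orbit follows the orbit of one point of $\gamma$, and \eqref{eq:exp} gives $d(x,\gamma)\leq r_0\Lambda^{-m}$. Hence $d(x,\gamma)\leq C\sum_{j\in\Zz}\Lambda^{-|j|}\mathbf 1_B(T^jx)$ for every $x$. It follows that every invariant probability measure $\mu$ satisfies
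$$
\int d(x,\gamma)\,d\mu(x)\leq C\mu(B)\leq C\int q\,d\mu .
$$

Let $h$ be Lipschitz, with average $\bar h$ over $\gamma$. Solve $h-\bar h=w\circ T-w$ on the finite set $\gamma$, and extend $w$ to $\Tt^2$ with $\Lip(w)\leq C\Lip(h)$. Then $|h-\bar h-w\circ T+w|\leq C\Lip(h)\,d(\cdot,\gamma)$, so
$$
\int(f-\varepsilon q+h)\,d\mu\leq\beta(f)+\bar h-\big(\varepsilon-C\Lip(h)\big)\int q\,d\mu .
$$
The periodic measure on $\gamma$ gives the value $\beta(f)+\bar h$. If $C\Lip(h)<\varepsilon$, then every other invariant probability measure gives a smaller value.
\end{proof}

For $k\in\Zz^2$ let $\chi_k(x)=e^{2\pi ik\cdot x}$. We have
$$
L\chi_k=\ell(k)\chi_k,\qquad\text{where}\quad \ell(k)=-4\pi^2(k\cdot e_s)(k\cdot e_u).
$$
The eigenvectors of $A$ have irrational slopes, so $\ell(k)\neq0$ when $k\neq0$.

\begin{lemma}\label{lem:fourier}
Let $\mu$ be an invariant probability measure. Assume that there is $\tau>0$ such that $|\int\chi_k\,d\mu|\leq2e^{-\tau|\ell(k)|}$ for every $k\in\Zz^2$. Then $\mu$ is Lebesgue measure.
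\end{lemma}

\begin{proof}
Fix $k\neq0$ and define $k_n\in\Zz^2$ by $\chi_{k_n}=(\chi_k\circ T^n)\,\overline{\chi_k}$. Then $k_n\cdot e_u=(\lambda^n-1)\,k\cdot e_u$ and $k_n\cdot e_s=(\lambda^{-n}-1)\,k\cdot e_s$, so
$$
|\ell(k_n)|=|2-\lambda^n-\lambda^{-n}|\,|\ell(k)|\to\infty .
$$
Thus $\int\chi_{k_n}\,d\mu\to0$. Let $P$ be the orthogonal projection of $L^2(\mu)$ onto the invariant functions. By the mean ergodic theorem,
$$
\Big|\int\chi_k\,d\mu\Big|^2\leq\|P\chi_k\|^2_{L^2(\mu)}=\lim_{N\to\infty}\frac1N\sum_{n=1}^N\int\chi_{k_n}\,d\mu=0 .
$$
So all Fourier coefficients of $\mu$ with $k\neq0$ vanish.
\end{proof}

\section{Ordered sets}\label{sec:ordered}

\begin{defn}\label{def:ordered}
Let $0<\delta\leq r_0$. A nonempty compact set $K$ with $T(K)=K$ is \textit{$\delta$-ordered} if there is $\sigma\in\{1,-1\}$ such that
$$
\sigma\,(y-x)_s\,(y-x)_u\geq0\quad\text{for all }x,y\in K\text{ with }d(x,y)\leq\delta .
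$$
\end{defn}

Notice that the points of $K$ in a box with sides at most $\delta$ can be totally ordered in such a way that both coordinates are weakly monotone.

\begin{lemma}\label{lem:cover}
For every $0<\delta\leq r_0$ there is $C>0$ such that, for $0<\rho\leq\delta$, every $\delta$-ordered set can be covered by at most $C(\log(1/\rho))^C$ balls of radius $\rho$.
\end{lemma}

\begin{proof}
Let $K$ be $\delta$-ordered and let $N(\rho)$ be the least number of closed balls of radius $\rho$ needed to cover it. All constants below depend only on $\delta$ and $A$. Choose $m\geq0$ with $\delta/\Lambda<\Lambda^m\rho\leq\delta$. Applying $T^m$ to an optimal cover, we cover $K$ by $N(\rho)$ boxes whose stable sides are at most $2\Lambda\rho^2/\delta$ and whose diameters are at most $2\delta$.

Let $S$ be a ball of radius $\delta/2$, and lift it to the plane. Each of the above boxes has at most one lift which meets the lift of $S$. So the stable coordinates of the points of $K\cap S$ lie in $N(\rho)$ intervals of length $2\Lambda\rho^2/\delta$. Using $T^{-m}$, we get the same for the unstable coordinates. Now cut $S$ by a grid of mesh $\rho^2$ into half-open squares. The set $K\cap S$ meets at most $CN(\rho)$ rows and at most $CN(\rho)$ columns. The squares which it meets form a monotone chain, and each step along the chain enters a new row or a new column. Hence there are at most $2CN(\rho)$ such squares.

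A bounded number of balls $S$ cover the torus, so $N(\rho^2)\leq CN(\rho)$. By induction, $N(\delta^{2^i})\leq C^{i+1}$ for $i\geq0$, and the lemma follows.
\end{proof}

Denote by $\Oo(\delta,n)$ the set of periodic measures whose orbit has period at most $n$ and lies within distance $1/n$ of some $\delta$-ordered set. The ordered set may depend on the orbit.

\begin{lemma}\label{lem:count}
For every $0<\delta\leq r_0$, we have $\lim_{n\to\infty}\frac1n\log\#\Oo(\delta,n)=0$.
\end{lemma}

\begin{proof}
Fix a small $\rho>0$ and a finite $\rho$-dense set $F\subset\Tt^2$. Let $N$ be the bound in Lemma~\ref{lem:cover}, and let $m\geq1$ be the largest integer with $6\rho\Lambda^m\leq r_0$. If $n\geq1/\rho$, then each orbit to be counted is covered by at most $N$ balls of radius $3\rho$ with centres in $F$. There are at most $2^{\#F}$ such families of balls.

Suppose that $x$ and $y$ have period $p$, and that $T^{jm}x$ and $T^{jm}y$ lie in a common ball of radius $3\rho$ for each $0\leq j\leq p/m$. Then their orbits stay within distance $r_0$ at all times, and $x=y$ by \eqref{eq:exp}. Therefore
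$$
\#\Oo(\delta,n)\leq n\,2^{\#F}N^{n/m+1},
$$
and $\limsup_n\frac1n\log\#\Oo(\delta,n)\leq(\log N)/m$. The right-hand side tends to zero with $\rho$.
\end{proof}

For the rest of this section, $X$ is an infinite $\delta$-ordered set on which $T$ is minimal, and the constants may depend on $X$. We will find pairs of short periodic orbits which are very close to $X$ but are distributed differently.

First we code $X$. By Lemma~\ref{lem:cover}, the stable and unstable coordinates take a null set of values on the full lift of $X$ to $\Rr^2$. So almost every line parallel to $e_s$ or to $e_u$ misses this lift, and then so do its integer translates. Cover $\Tt^2$ by finitely many boxes with sides at most $\delta$ lying on such lines. Remove from each box the preceding ones, and cut what remains into boxes along the same lines and their translates. In this way we obtain finitely many disjoint open boxes with sides at most $\delta$, whose union contains $X$ and whose boundaries are at distance greater than some $\eta>0$ from $X$.

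We regard these boxes as letters. The \textit{itinerary} of $x\in X$ is the sequence $(i_t(x))_{t\in\Zz}$, where $i_t(x)$ is the box containing $T^tx$. By \eqref{eq:exp}, the itineraries conjugate $T|_X$ to an infinite minimal subshift. Let $\Ww_n$ be the set of its words of length $n$. The \textit{extension graph} of $W\in\Ww_n$ is the bipartite graph on two copies of the alphabet which has an edge $(a,b)$ whenever $aWb\in\Ww_{n+2}$. Subshifts whose extension graphs have no cycles are studied in \cite{B+15,DP21}, where it is also shown how this condition controls the number of words.

\begin{lemma}\label{lem:forest}
There is $n_0\geq1$ such that the extension graph of every word of length at least $n_0$ has no cycle.
\end{lemma}

\begin{proof}
Choose $n_0$ with $r_0\Lambda^{-n_0}<\eta$. Let $W\in\Ww_n$ with $n\geq n_0$, and let $X_W$ be the set of $x\in X$ with $i_0(x)\cdots i_{n-1}(x)=W$. This set lies in one box, so it is totally ordered. We claim that the level sets of $i_n$ and of $i_{-1}$ in $X_W$ are intervals for this order.

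Let $x\leq y\leq z$ in $X_W$, and put $v=y-x$ and $w=z-x$. Then $v_u=\theta w_u$ and $v_s=\theta'w_s$ with $\theta,\theta'\in[0,1]$. Suppose that $T^nx$ and $T^nz$ lie in the same box $b$. Since $|A^nw|\leq\Lambda\delta$, the choice of $r_0$ shows that $A^nw$ is the vector joining them inside $b$. Hence $T^nx+\theta(A^nw)_ue_u\in b$. The distance from this point to $T^ny$ is at most $|(A^nv)_s|\leq r_0\Lambda^{-n}<\eta$, so $T^ny\in b$. Likewise, if $T^{-1}x$ and $T^{-1}z$ lie in the same box $a$, then $T^{-1}x+\theta'(A^{-1}w)_se_s\in a$. By \eqref{eq:exp}, the distance from this point to $T^{-1}y$ is at most $|(A^{-1}v)_u|\leq r_0\Lambda^{-n}<\eta$, so $T^{-1}y\in a$. This proves the claim.

The edges $(a,b)$ of the extension graph thus correspond to the disjoint nonempty intervals $\{i_{-1}=a,\ i_n=b\}$ of $X_W$. Suppose that there is a cycle. Let $(a,b)$ be its first edge for the order, and let $(a,b')$ and $(a',b)$ be the two adjacent edges of the cycle. If $(a,b')$ precedes $(a',b)$, then it lies between two intervals on which $i_n=b$, so $b'=b$. Otherwise, we get $a'=a$ in the same way. Both conclusions are absurd.
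\end{proof}

For $n\geq2$, the \textit{Rauzy graph} $G_n$ has vertex set $\Ww_{n-1}$, and each word of $\Ww_n$ is an edge from its prefix to its suffix. It is strongly connected because $X$ is minimal. Let $Z_n$ be its space of flows, that is, of functions $\xi\colon\Ww_n\to\Rr$ such that
$$
\sum_a\xi(aV)=\sum_b\xi(Vb)\quad\text{for every }V\in\Ww_{n-1}.
$$
We endow it with the $\ell^1$ norm. Denoting the common value of the two sums by $(\pi\xi)(V)$, we get a linear map $\pi\colon Z_n\to Z_{n-1}$ for $n\geq3$.

As for any strongly connected graph, $Z_n$ is spanned by the indicator functions of the simple directed cycles, and
\begin{equation}\label{eq:dim}
\dim Z_n=\#\Ww_n-\#\Ww_{n-1}+1 .
\end{equation}
Since $X$ is infinite, the Morse--Hedlund theorem gives $\dim Z_n\geq2$.

\begin{lemma}\label{lem:flows}
Let $N=n_0+1$ and $r=\dim Z_N$. For every $n\geq N$, we have $\#\Ww_n\leq Cn$ and
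$$
\|\xi\|\leq Cn^r\,\|\pi^{n-N}\xi\|\quad\text{for all }\xi\in Z_n .
$$
\end{lemma}

\begin{proof}
Let $n>N$ and let $\xi\in Z_n$ satisfy $\pi\xi=0$. For $W\in\Ww_{n-2}$, the numbers $\xi(aWb)$ are weights on the edges of a forest, by Lemma~\ref{lem:forest}, and they add up to zero at each vertex. Removing one leaf at a time, we see that they all vanish. Hence $\pi^{n-N}\colon Z_n\to Z_N$ is injective for $n\geq N$. In particular $\dim Z_n\leq r$, and \eqref{eq:dim} gives $\#\Ww_n\leq Cn$.

Take a basis $c_1,\ldots,c_k$ of $Z_n$ formed by simple cycles. Then $k\leq r$, and the vectors $\pi^{n-N}c_i$ are linearly independent, have integer entries and have norm $\|c_i\|\leq Cn$. The matrix which they form has a $k\times k$ minor of absolute value at least one. By Cramer's rule, the coordinates of any $\xi\in Z_n$ in this basis are at most $Cn^{r-1}\|\pi^{n-N}\xi\|$ in absolute value. The estimate follows.
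\end{proof}

\begin{proposition}\label{prop:pair}
There are integers $j,M\geq1$ such that, for infinitely many $n$, there exist periodic measures $\nu$ and $\nu'$ whose orbits have period at most $Mn$, lie within distance $M\Lambda^{-n/2}$ of $X$, and satisfy
$$
\Big|\int\varphi_j\,d(\nu-\nu')\Big|\geq\frac1{Mn^2}.
$$
\end{proposition}

\begin{proof}
Consider the nested windows $J_m=\{-\lfloor m/2\rfloor,\ldots,\lceil m/2\rceil-1\}$. By \eqref{eq:exp}, two points of $X$ whose itineraries agree on $J_m$ are at distance at most $C\Lambda^{-m/2}$. For each $m$ and each $W\in\Ww_m$, choose a point $x_W\in X$ whose itinerary on $J_m$ is $W$.

Let $n>N$. Choose two linearly independent simple cycles $c$ and $c'$ of $G_n$, with lengths $p,p'\leq Cn$. For $N\leq m\leq n$, set
$$
\xi_m=\pi^{n-m}\Big(\frac cp-\frac{c'}{p'}\Big),\qquad S_m(h)=\sum_{W\in\Ww_m}\xi_m(W)h(x_W),\qquad \kappa=\|\xi_N\| .
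$$
The entries of each $\xi_m$ add up to zero. By Lemma~\ref{lem:flows}, $\|\xi_m\|\leq Cm^r\kappa$ and $\xi_N\neq0$. Since $pp'\xi_N$ has integer entries,
\begin{equation}\label{eq:kappa}
\kappa\geq\frac1{pp'}\geq\frac1{Cn^2}.
\end{equation}
For a Lipschitz function $h$, we have $|S_N(h)|\leq C\kappa\Lip(h)$ and
$$
|S_{m+1}(h)-S_m(h)|\leq C\Lambda^{-m/2}\,\|\xi_{m+1}\|\,\Lip(h).
$$
Summing over $m$, we obtain a constant $C$, independent of $n$, such that
\begin{equation}\label{eq:S}
|S_n(h)|\leq C\kappa\Lip(h).
\end{equation}

For $W\in\Ww_N$, the points whose itinerary on $J_N$ is $W$ form an open and closed subset of $X$. Extend its indicator function from $X$ to a smooth function $h_W$ on $\Tt^2$. Then $S_n(h_W)=\xi_N(W)$, so $\sum_W|S_n(h_W)|=\kappa$. By \eqref{eq:S}, there are $\psi_W\in\Pp$, close to $h_W$ in the $C^1$ norm and independent of $n$, such that $\sum_W|S_n(\psi_W)|\geq\kappa/2$. These polynomials involve only finitely many of the functions $\varphi_j$, and $S_n$ vanishes on constants. In view of \eqref{eq:kappa}, there is therefore one index $j$ such that
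\begin{equation}\label{eq:mode}
|S_n(\varphi_j)|\geq\frac1{Cn^2}\quad\text{for infinitely many }n.
\end{equation}

Finally, let $W$ run periodically through the edges of $c$. If $W'$ follows $W$, then the itineraries of $Tx_W$ and $x_{W'}$ agree on $J_{n-2}$, so $d(Tx_W,x_{W'})\leq C\Lambda^{-n/2}$. By the closing lemma, the points $x_W$ are followed within $C\Lambda^{-n/2}$ by an orbit whose period divides $p$. Let $\nu$ be its periodic measure, and define $\nu'$ from $c'$ in the same way. Then
$$
\Big|\int\varphi_j\,d(\nu-\nu')-S_n(\varphi_j)\Big|\leq C\Lambda^{-n/2},
$$
and the proposition follows from \eqref{eq:mode}.
\end{proof}

\section{Twisting functions}\label{sec:twist}

\noindent
The maximizing measures of $f$ form a compact convex set. So, if $f$ is twisting, the integrals $\int Lf\,d\mu$ over these measures have the same sign and are bounded away from zero. Moreover, if $f_n\to f$ uniformly, then every weak$^*$ limit of maximizing measures of $f_n$ maximizes $f$. Hence the twisting functions form an open subset of $C^3(\Tt^2)$.

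The next proof exchanges the futures of two orbits, as in Aubry--Mather theory \cite{AL83}. In ergodic optimization, Lopes, Oliveira and Thieullen \cite{LOT11} used this exchange to get a monotone support from a pointwise twist condition. Here the condition is only required on average, and the order obtained is local.

\begin{lemma}\label{lem:order}
If $f$ is twisting, then $K_f$ is $\delta$-ordered for some $\delta>0$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the sign of $\int Lf\,d\mu$ for maximizing $\mu$. Every limit of empirical measures of longer and longer pieces of orbits in $K_f$ is maximizing. So there are $c,C>0$ such that
\begin{equation}\label{eq:birkhoff}
\sigma\sum_{t=0}^{n-1}Lf(T^tx)\geq cn-C\quad\text{for all }x\in K_f\text{ and }n\geq1 .
\end{equation}

Let $x,y\in K_f$ with $d(x,y)\leq r_0$, write $y-x=ae_s+be_u$ and assume that $ab\neq0$. Put $x_t=T^tx$, $a_t=\lambda^{-t}a$ and $b_t=\lambda^tb$. For a function $h$, define
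$$
\Delta_th=h(x_t+a_te_s+b_te_u)-h(x_t+a_te_s)-h(x_t+b_te_u)+h(x_t).
$$
The function $R$ in \eqref{eq:R} is nonnegative, and it vanishes at the first and last of these four points, which are $T^ty$ and $T^tx$. Thus $\Delta_tR\leq0$, which means that $\Delta_tf\geq\Delta_{t+1}U-\Delta_tU$. By uniform continuity, $\Delta_tU\to0$ as $t\to\pm\infty$. Therefore
\begin{equation}\label{eq:exchange}
\sum_{t\in\Zz}\Delta_tf\geq0 ,
\end{equation}
where the series converges absolutely by the estimates which follow.

Let $I$ be the interval of integers $t$ such that $|a_t|\leq1$ and $|b_t|\leq1$. Notice that $a_tb_t=ab$ for all $t$. For $t\in I$, since $f$ is $C^3$,
\begin{align*}
\Delta_tf&=ab\int_0^1\!\!\int_0^1Lf(x_t+\theta a_te_s+\theta'b_te_u)\,d\theta\,d\theta'\\
&=ab\,\big(Lf(x_t)+O(|a_t|+|b_t|)\big).
\end{align*}
For $t\notin I$,
$$
|\Delta_tf|\leq2\Lip(f)\min\{|a_t|,|b_t|\}=\frac{2\Lip(f)\,|ab|}{\max\{|a_t|,|b_t|\}} .
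$$
Summing geometric series, we find that
$$
\sum_{t\in\Zz}\Delta_tf=ab\Big(\sum_{t\in I}Lf(x_t)+O(1)\Big),
$$
where $O(1)$ is bounded independently of $x$ and $y$. The length of $I$ tends to infinity as $d(x,y)\to0$. So, by \eqref{eq:birkhoff}, there is $\delta>0$ such that the last bracket has sign $\sigma$ whenever $d(x,y)\leq\delta$. Then \eqref{eq:exchange} gives $\sigma ab\geq0$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:twist}}
Adding a constant to $f$, we may assume that $f$ is a linear combination of the $\varphi_j$. Let $\mathcal U$ be the set of all functions $f+g$ with $g$ as in the statement, and suppose that no element of $\mathcal U$ is twisting.

We have $L\varphi_j=\ell_j\varphi_j$, where $\ell_j=\ell(k)$ if $\varphi_j$ has frequency $k$. So $e^{tL}$ is defined on $\Pp$ for all real $t$. Since $f$ has finitely many nonzero coefficients, there is $\tau>0$ such that $e^{tL}f\in\mathcal U$ for $|t|\leq\tau$. Let $V$ be the span of $\varphi_1,\ldots,\varphi_J$, where $J$ is any integer so large that $f\in V$. The essential point is that $\tau$ does not depend on $J$.

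The restriction of $\beta$ to $V$ is convex and Lipschitz, hence differentiable almost everywhere. Let $h\in\mathcal U\cap V$ be a point of differentiability. Integration against any maximizing measure of $h$ is a subgradient of $\beta$ at $h$, so it equals the derivative $D\beta(h)$. As $h$ is not twisting, we get
$$
D\beta(h)(Lh)=0\quad\text{for almost every }h\in\mathcal U\cap V .
$$
The set $\mathcal U\cap V$ is open in $V$. Choose an open neighbourhood $B$ of $f$ in $V$ such that $e^{tL}B\subset\mathcal U\cap V$ for $|t|\leq\tau$. Each $e^{tL}$ is a linear automorphism of $V$, so it preserves null sets. By Fubini's theorem, for almost every $h\in B$ the Lipschitz function $t\mapsto\beta(e^{tL}h)$ has zero derivative almost everywhere in $[-\tau,\tau]$. It is then constant, and by continuity
\begin{equation}\label{eq:invariance}
\beta(e^{tL}h)=\beta(h)\quad\text{for all }h\in B\text{ and }|t|\leq\tau .
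\end{equation}

Let $\mu$ be any maximizing measure of $f$, and let $g\in V$. For small $s>0$ and $|t|\leq\tau$, equation \eqref{eq:invariance} gives
\begin{align*}
s\int g\,d\mu&\leq\beta(f+sg)-\beta(f)\\
&=\beta(e^{tL}f+se^{tL}g)-\beta(e^{tL}f)\leq s\,\|e^{tL}g\|_\infty .
\end{align*}
Take $g=\pm\varphi_j$ and $t=-\tau\operatorname{sign}(\ell_j)$. Since $J$ is arbitrary, we obtain
$$
\Big|\int\varphi_j\,d\mu\Big|\leq e^{-\tau|\ell_j|}\quad\text{for every }j\geq1 .
$$
By Lemma~\ref{lem:fourier}, Lebesgue measure is the only maximizing measure of $f$. But then $K_f=\Tt^2$, so the Dirac measure at the fixed point $0$ is also maximizing. This is a contradiction. \qed

\section{Proof of Theorems~\ref{th:dim} and~\ref{th:main} and Corollary~\ref{cor:main}}\label{sec:proof}

\noindent
To prove Theorem~\ref{th:dim}, we cover the exceptional parameters by a subexponential number of exponentially short intervals. Gaiv\~ao and Nogueira \cite{GN22} use a covering of this kind for the exceptional slopes of piecewise affine contractions.

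\subsection{Proof of Theorem~\ref{th:dim}}
For integers $j\geq1$ and $m\geq1/r_0$, let $E_{j,m}$ be the set of $f\in C^0(\Tt^2)$ with the following property: for infinitely many $n$, there are $\nu,\nu'\in\Oo(1/m,n)$ such that
\begin{equation}\label{eq:E}
\Big|\int\varphi_j\,d(\nu-\nu')\Big|\geq n^{-3}\qquad\text{and}\qquad\Big|\int f\,d(\nu-\nu')\Big|\leq e^{-n/m}.
\end{equation}
For each $n$ this is a closed condition on $f$, so $E_j:=\bigcup_mE_{j,m}$ is a Borel set.

We prove (a). Let $f$ be a twisting function without a periodic maximizing measure, and let $X$ be a minimal subset of $K_f$. Then $X$ is infinite, and it is $\delta$-ordered for some $\delta$ by Lemma~\ref{lem:order}. Let $j$ and $M$ be given by Proposition~\ref{prop:pair}, and let $\nu,\nu'$ be the measures which it provides for a large integer $n'$. The function $R$ in \eqref{eq:R} is H\"older, say with exponent $\alpha$, and it vanishes on $X$. Hence
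$$
\Big|\int f\,d(\nu-\nu')\Big|=\Big|\int R\,d(\nu-\nu')\Big|\leq C\Lambda^{-\alpha n'/2}.
$$
Choose $m$ with $1/m\leq\delta$ and $M/m<\frac\alpha2\log\Lambda$, and put $n=Mn'$. If $n'$ is large, then $\nu,\nu'\in\Oo(1/m,n)$ and \eqref{eq:E} holds. So $f\in E_{j,m}$.

We prove (b). Fix $f$, $j$ and $m$. For a given $n$ and a given pair $(\nu,\nu')$, the values of $t$ for which $f+t\varphi_j$ satisfies \eqref{eq:E} lie in an interval of length at most $2n^3e^{-n/m}$. For every $n_1$, these intervals with $n\geq n_1$ cover the set $\{t\colon f+t\varphi_j\in E_{j,m}\}$. By Lemma~\ref{lem:count},
$$
\sum_{n\geq1}\big(\#\Oo(1/m,n)\big)^2\big(2n^3e^{-n/m}\big)^s<\infty\quad\text{for every }s>0 .
$$
So this set has Hausdorff dimension zero, and the same is true of the union over $m$. \qed

\subsection{Proof of Theorem~\ref{th:main}}
By Theorem~\ref{th:twist}, applied with the numbers $\varepsilon_j/3$, there is a twisting function $f_1\in\Pp$ whose coefficient on $\varphi_j$ differs from that of $f$ by less than $\varepsilon_j/3$, for every $j$. Choose numbers $0<\eta_j<\varepsilon_j/3$ with $\sum_j\eta_j\|\varphi_j\|_{C^3}$ so small that
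$$
F(\mathbf t)=f_1+\sum_{j\geq1}t_j\varphi_j
$$
is twisting for every $\mathbf t$ in the cube $Q=\prod_j[-\eta_j,\eta_j]$. Endow $Q$ with the product of the normalized Lebesgue measures. The map $F\colon Q\to C^0(\Tt^2)$ is continuous. By Theorem~\ref{th:dim}(b) and Fubini's theorem, each of the Borel sets $F^{-1}(E_j)$ has measure zero. So, by Theorem~\ref{th:dim}(a), there is $\mathbf t\in Q$ such that $F(\mathbf t)$ has a periodic maximizing measure.

Let $q$ be the polynomial which Lemma~\ref{lem:lock} gives for $F(\mathbf t)$. Choose $\varepsilon>0$ so that the coefficient of $\varepsilon q$ on $\varphi_j$ is less than $\varepsilon_j/3$ in absolute value, for every $j$. The function $F(\mathbf t)-\varepsilon q$ is locked. Being locked is an open condition in the Lipschitz norm, so
$$
f_1+\sum_{j=1}^Jt_j\varphi_j-\varepsilon q
$$
is locked for large $J$. Up to an additive constant, which plays no role, this function has the required form. \qed

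\subsection{Proof of Corollary~\ref{cor:main}}
The locked functions are open in $\mathcal B$ because the embedding in the Lipschitz functions is continuous. Any nonempty open subset of $\mathcal B$ contains a set $f+V_0$, where $f\in\Pp$ and $V_0$ is a neighbourhood of zero. Choose neighbourhoods $V_j$ of zero with $V_j+V_j\subset V_{j-1}$, and numbers $\varepsilon_j>0$ such that $t\varphi_j\in V_j$ whenever $|t|<\varepsilon_j$. Every finite sum $\sum_jt_j\varphi_j$ with $|t_j|<\varepsilon_j$ then belongs to $V_0$. By Theorem~\ref{th:main}, the set $f+V_0$ contains a locked function.

The spaces in (i)--(iv) embed continuously in $C^1(\Tt^2)$, and in each of them every function is the limit of its Fej\'er means. So they satisfy the hypotheses. \qed

\end{document}
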